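\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Stress}{\mathcal S}
\newcommand{\K}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\hp}{\hat p}

\title{Affine stresses, chambers, and Kalai's reconstruction conjectures}
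\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P$ be a simplicial $d$-polytope and let $2\le i\le d/2$. Murai, Novik, and Zheng proved that if $d>2i$ and $P$ has no missing faces of dimension $\ge d-i+1$, then the affine $i$-stresses of $P$ determine its affine type. We settle the remaining case $d=2i$. This completes the proof of a conjecture of Novik and Zheng, and of Kalai's conjecture on prime polytopes, which was open for $d=4$. More generally, with no assumption on missing faces, we cut $P$ into chambers and show that the derivatives of order $i-1$ of the affine $i$-stresses span exactly the affine dependencies generated by the chambers. From this we deduce Kalai's 1994 conjecture that the $(i-1)$-skeleton and the space of affine $i$-stresses determine the combinatorial type of every simplicial $d$-polytope.
\end{abstract}

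\section{Introduction}

How much of a simplicial polytope can be recovered from its affine stresses of one fixed degree? In degree one the answer is classical. The affine $1$-stresses are the affine dependencies of the vertices, and these determine the polytope up to affine equivalence. In degrees above half the dimension there are no nonzero stresses. This paper treats all the degrees in between. Most definitions are postponed to Section 2.

Let $P\subset\R^d$ be a simplicial $d$-polytope with vertices $p(1),\dots,p(n)$. As in \cite{Lee,MNZ}, the space $\Stress_i(P)$ of affine $i$-stresses is a space of homogeneous polynomials of degree $i$ in $R=\R[x_1,\dots,x_n]$. We are concerned with two conjectures.

\begin{conjecture}\label{conj:aff}
Let $2\le i\le d/2$. If a simplicial $d$-polytope $P$ has no missing faces of dimension $\ge d-i+1$, then $\Stress_i(P)$ determines $P$ up to affine equivalence.
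\end{conjecture}

\begin{conjecture}\label{conj:comb}
Let $2\le i\le d/2$. The combinatorial type of any simplicial $d$-polytope $P$ is determined by the $(i-1)$-skeleton of $P$ together with $\Stress_i(P)$.
\end{conjecture}

For $i=2$, and with the graph of $P$ included in the data, Conjecture \ref{conj:aff} is due to Kalai (see \cite{NZ1}). The general form is due to Novik and Zheng \cite{NZ2}, who proved it when $P$ has no missing faces of dimension $\ge d-2i+2$. Cruickshank, Jackson, and Tanigawa \cite{CJT} proved Kalai's case for polytopes with generic vertex coordinates. The strongest result to date is that of Murai, Novik, and Zheng \cite[Theorem 3.1]{MNZ}. They proved the conjecture for $d>2i$ by showing that, for every $k<i$, the space $\Stress_k$ is spanned by the derivatives of the elements of $\Stress_i$. That stronger assertion is false for $d=2i\ge6$ (see \cite{MNZ,NZ3} and Section 5), and the case $d=2i$ was left open.

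Conjecture \ref{conj:comb} was posed by Kalai in 1994 \cite[Conjecture 7]{Kalai}. It was proved in \cite{NZ1} for $i=2$ and for $i$-neighborly polytopes, and in \cite{NZ2} for polytopes with no missing faces of dimension $\ge d-2i+2$. It also holds for the polytopes covered by \cite{MNZ}. To our knowledge, it was open in general for every $i\ge3$.

We prove both conjectures in full. Write $R_k\circ\Stress_i$ for the span of all partial derivatives of order $k$ of the elements of $\Stress_i$.

\begin{theorem}\label{thm:aff}
Let $(\Delta,p)$ be the boundary complex of a simplicial $d$-polytope with its natural embedding, or a $\Z/2\Z$-homology $(d-1)$-sphere with a generic embedding. Let $2\le i\le d/2$. If $\Delta$ has no missing faces of dimension $\ge d-i+1$, then
\[
R_{i-1}\circ\Stress_i(\Delta,p)=\Stress_1(\Delta,p).
\]
In particular, Conjecture \ref{conj:aff} holds.
\end{theorem}

The assumption on missing faces can be removed once the conclusion is suitably restated. For $\Delta=\partial P$, let $\Delta(d-i)$ be the complex of all vertex sets whose subsets of size at most $d-i+1$ are faces of $\Delta$. Let $X$ be the union of the simplices $\conv p(G)$ with $G\in\Delta(d-i)$ and $|G|\le d$. We call the connected components of $P\setminus X$ the \emph{$i$-chambers} of $P$. For a chamber $C$, let $V(C)$ be the set of vertices of $P$ in the closure of $C$. The $2$-chambers are the interiors of the prime components of $P$. Under the hypothesis of Conjecture \ref{conj:aff}, there is only one $i$-chamber.

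\begin{theorem}\label{thm:chambers}
Let $P$ be any simplicial $d$-polytope and let $2\le i\le d/2$. Then $R_{i-1}\circ\Stress_i(P)$ is the sum, over the $i$-chambers $C$ of $P$, of the spaces of affine dependencies of $V(C)$.
\end{theorem}

This lets us describe all the polytopes that share their $(i-1)$-skeleton and their affine $i$-stresses with $P$.

\begin{theorem}\label{thm:comb}
Let $2\le i\le d/2$, and let $P$ and $P'$ be simplicial $d$-polytopes with vertices $p(1),\dots,p(n)$ and $p'(1),\dots,p'(n)$. The following are equivalent.
\begin{enumerate}
\item[(1)] $P$ and $P'$ have the same $(i-1)$-skeleton, and $\Stress_i(P)=\Stress_i(P')$.
\item[(2)] $\partial P=\partial P'$, and for each $i$-chamber $C$ of $P$ there is an affine map taking $p(v)$ to $p'(v)$ for all $v\in V(C)$.
\end{enumerate}
In particular, Conjecture \ref{conj:comb} holds.
\end{theorem}

The proofs use the $g$-theorem and the duality between stresses and quotients of the Stanley--Reisner ring, as in \cite{MNZ}. In place of graded Betti numbers, we study what happens when the origin moves. Suppose that a linear form $a$ annihilates all affine $i$-stresses. Multiplying by $a$ and then dividing by the Lefschetz element defines an endomorphism $T$ of the degree $i-1$ part of an Artinian reduction. We take the coordinates of the origin to be indeterminates, and show that $T$ is diagonalizable, with eigenvalues that are linear in these coordinates. The eigenspaces then split the fundamental cycle of the sphere into cycles on each of which $a$ is affine. When $d=2i$ there is an obstruction to this splitting. It turns out to be a rational function of negative degree with no poles, so it vanishes.

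Several ingredients have precedents. For $i=2$, the forms $a$ above make up the shared stress kernel of Gortler, Healy, and Thurston \cite{GHT}. Differentiation with respect to transcendental parameters is central to \cite{PP,KX}, and orders of vanishing along facet determinants are used in \cite{LNS}. Splitting a form by means of projections goes back to Harrison \cite{Harrison}. The complex $\Delta(d-i)$ comes from work on the Generalized Lower Bound Theorem \cite{BD,MN}.

The paper is organized as follows. Section 2 contains the background and several lemmas. In Section 3 we characterize the linear forms that annihilate all affine $i$-stresses and deduce Theorem \ref{thm:aff}. Section 4 contains the proofs of Theorems \ref{thm:chambers} and \ref{thm:comb}. Section 5 discusses stresses of intermediate degree, where one question remains open.

\section{Preparations}

\subsection{Polytopes, spheres, and cycles}

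We use the standard terminology of \cite{Stanley96,Ziegler}. All complexes have their vertices in $[n]=\{1,\dots,n\}$. A \emph{missing face} of $\Delta$ is a minimal non-face $F$, and its dimension is $|F|-1$. We write $\st(v)$ and $\lk(v)$ for the star and the link of a vertex $v$, and $\Delta_W$ for the subcomplex induced by $W$.

Let $\Delta$ have vertex set $[n]$ and let $p:[n]\to\R^d$. We call $(\Delta,p)$ \emph{admissible} in either of two cases:
\begin{itemize}
\item $\Delta$ is the boundary complex of a simplicial $d$-polytope with vertices $p(v)$ (the \emph{natural} embedding);
\item $\Delta$ is a $\Z/2\Z$-homology $(d-1)$-sphere and the coordinates of the points $p(v)$ are algebraically independent over $\mathbb Q$ (a \emph{generic} embedding).
\end{itemize}
In both cases $\Delta$ is an $\R$-homology sphere \cite[Lemma 2.1]{KX}. We fix a fundamental cycle $[\Delta]$ with coefficients $\pm1$. For a chain $c$, let $V(c)$ be the union of the faces that occur in $c$. The complex $\Delta(d-i)$ is defined as in the introduction. It equals $\Delta$ when $\Delta$ has no missing faces of dimension $\ge d-i+1$.

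The next lemma is a variant of an argument in \cite{BD,MN}.

\begin{lemma}\label{lem:radon}
Let $\Delta=\partial P$ for a simplicial $d$-polytope $P$, and let $2\le i\le d/2$. Let $G\in\Delta(d-i)$, and let $F$ be a set whose subsets of size at most $i$ are faces of $\Delta$. Then no nonzero affine dependence $(\alpha_v)$ of the vertices satisfies $\{v:\alpha_v>0\}\subseteq F$ and $\{v:\alpha_v<0\}\subseteq G$. In particular, the sets $\conv p(G)$, $G\in\Delta(d-i)$, are simplices that form a geometric realization of $\Delta(d-i)$.
\end{lemma}

\begin{proof}
Take such a dependence with minimal support, and let $F'$ and $G'$ be its positive and negative parts. It is a circuit, so $|F'|+|G'|\le d+2$. The convex hulls of the disjoint sets $p(F')$ and $p(G')$ meet, so neither $F'$ nor $G'$ is a face of $\Delta$. Hence $|F'|\ge i+1$ and $|G'|\ge d-i+2$, a contradiction. For the last statement, let $F$ and $G$ both range over $\Delta(d-i)$.
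\end{proof}

\subsection{Affine stresses and the $g$-theorem}

Put $\hp(v)=(1,p(v))\in\R^{d+1}$, with coordinates indexed by $0,\dots,d$, and let $\theta_j=\sum_v\hp(v)_jx_v$. Let $I_\Delta\subset R$ be the Stanley--Reisner ideal of $\Delta$, let $\R[\Delta]=R/I_\Delta$, and set
\[
\bar A=\R[\Delta]/(\theta_0,\dots,\theta_d).
\]
The ring $R$ acts on itself by $q\circ\lambda=q(\partial/\partial x_1,\dots,\partial/\partial x_n)\lambda$. The space $\Stress_i=\Stress_i(\Delta,p)$ of \emph{affine $i$-stresses} consists of the elements of $R_i$ that are annihilated by $I_\Delta+(\theta_0,\dots,\theta_d)$. The action $\circ$ identifies $\Stress_i$ with the dual space of $\bar A_i$. We write $x_F=\prod_{v\in F}x_v$, and $\supp\mu$ for the set of indices of the variables that divide a monomial $\mu$.

Our main object is the space
\[
\K_i=\K_i(\Delta,p)=\{a\in R_1: a\circ\Stress_i=0\}=\{a\in R_1: a\bar A_{i-1}=0\}.
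\]
It is the annihilator in $R_1$ of $R_{i-1}\circ\Stress_i$, and it contains $\theta_0,\dots,\theta_d$. We say that $a=\sum a_vx_v$ is \emph{affine on} $W\subseteq[n]$ if some linear form $f$ on $\R^{d+1}$ satisfies $a_v=f(\hp(v))$ for all $v\in W$. Equivalently, $a$ annihilates the affine dependencies of $p(W)$.

Let $h_j$ denote the $h$-numbers and let $g_j=h_j-h_{j-1}$. We need the following form of the $g$-theorem. It is proved in \cite{Stanley80,McMullen} for polytopes and in \cite{Adiprasito,PP,KX} for spheres; see in particular \cite[Theorem 1.3]{KX}.

\begin{theorem}\label{thm:g}
If $(\Delta,p)$ is admissible, then $\dim\bar A_j=g_j(\Delta)$ for $j\le\lceil d/2\rceil$, and $\bar A_j=0$ for $j>d/2$.
\end{theorem}

One consequence is that a stress of middle degree cannot be confined to a hyperplane.

\begin{lemma}\label{lem:hyperplane}
Let $(\Delta,p)$ be admissible with $d=2i$, and suppose that $p(Z)$ lies in an affine hyperplane for some $Z\subseteq[n]$. Then $\bar A_i$ is spanned by the monomials whose support is not contained in $Z$.
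\end{lemma}

\begin{proof}
By duality, we must show that an affine $i$-stress $\lambda$ that involves only the variables $x_v$, $v\in Z$, is zero. If $p(Z)$ is affinely independent, then the equations $\theta_j\circ\lambda=0$ force all partial derivatives of $\lambda$ to vanish. This covers generic embeddings.

Now let $\Delta=\partial P$ and let $p(Z)$ be affinely dependent. Every face of $\Delta_Z$ spans a proper face of $Q=\conv p(Z)$, and this face is a simplex. Perform stellar subdivisions at the proper faces of $Q$ that are not simplices, in order of non-increasing dimension. Each subdivision is realized by adding one new vertex just beyond the face in question, without moving the old vertices \cite{ES}. The result is a simplicial polytope $Q'$ with $\Delta_Z\subseteq\partial Q'$. Thus $\lambda$ is an affine $i$-stress of $Q'$. Since $\dim Q'=\dim Q<2i$, Theorem \ref{thm:g} gives $\lambda=0$.
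\end{proof}

\subsection{Artinian reductions with a generic origin}

From now on $(\Delta,p)$ is admissible and $d\ge4$. Let $t=(t_0,\dots,t_d)$ be indeterminates, regarded as homogeneous coordinates of the origin, and let $\F=\R(t_0,\dots,t_d)$. For a linear form $f$ on $\F^{d+1}$, put $\theta_f=\sum_vf(\hp(v))x_v$. Let $\Theta_t=\{\theta_f:f(t)=0\}$. For a complex $\Gamma$, define
\[
A(\Gamma)=\F[\Gamma]/(\Theta_t)\cong\F[\Gamma][z]/(\theta_0-t_0z,\dots,\theta_d-t_dz),
\]
where $z=\theta_0/t_0$. In this ring,
\begin{equation}\label{eq:theta}
\theta_f=f(t)\,z\qquad\text{for every linear form }f.
\end{equation}

For an ordered $d$-set $F$, let $[F]$ be the determinant whose columns are $t$ and the vectors $\hp(v)$, $v\in F$. It is a real linear form in $t$ that vanishes on $\hp(F)$, and it is nonzero exactly when $p(F)$ is affinely independent. Let $\Sigma$ be the complex of all sets $F$ with $|F|\le d$ and $p(F)$ affinely independent. It contains $\Delta$. For every $(d-1)$-dimensional complex $\Gamma\subseteq\Sigma$, a basis of $\Theta_t$ is a linear system of parameters of $\F[\Gamma]$. If $\Gamma$ is also Cohen--Macaulay, then $\dim A(\Gamma)_j=h_j(\Gamma)$; see \cite{Stanley96}. We abbreviate $A=A(\Delta)$ and $A^v=A(\st(v))$. Note that $A/zA=\F\otimes_\R\bar A$.

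\begin{lemma}\label{lem:inj}
Multiplication by $z$ is injective on $A_{j-1}$ for $j\le\lceil d/2\rceil$, and on $A^v_{j-1}$ for $j\le d/2$.
\end{lemma}

\begin{proof}
For $\Gamma=\Delta$ or $\Gamma=\st(v)$, injectivity means that the degree $j$ part of $\R[\Gamma]/(\theta_0,\dots,\theta_d)$ has dimension $h_j(\Gamma)-h_{j-1}(\Gamma)$. For $\Delta$ this is Theorem \ref{thm:g}.

For the star, use $\theta_0$ to eliminate $x_v$. What remains is the quotient of $\R[\lk(v)]$ by the $d$ linear forms given by the coordinates of the vectors $p(u)-p(v)$. After a linear change of coordinates and a rescaling of the variables, these vectors become $(1,p'(u))$. Here $p'$ is either the natural embedding of a vertex figure or a generic embedding of $\lk(v)$ in $\R^{d-1}$. Now apply Theorem \ref{thm:g} to $(\lk(v),p')$, using $h_j(\st(v))=h_j(\lk(v))$ and $\lceil(d-1)/2\rceil=\lfloor d/2\rfloor$.
\end{proof}

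We will need to keep track of denominators. Let $\F_0\subset\F$ be the field of homogeneous rational functions of degree zero. For an irreducible polynomial $\rho\in\R[t]$, let $\OO_\rho$ be the localization of $\R[t]$ at $(\rho)$. Put $Z_\rho=\{v:\rho(\hp(v))=0\}$ if $\rho$ is a linear form, and $Z_\rho=\emptyset$ otherwise.

\begin{lemma}\label{lem:straight}
Let $\Gamma\subseteq\Sigma$, and let $\mu$ be a monomial of degree $d$ with support $G$. In $A(\Gamma)$, the monomial $\mu$ is an $\F_0$-linear combination of the $x_F$ with $G\subseteq F\in\Gamma$ and $|F|=d$. If $G\not\subseteq Z_\rho$, then the coefficients can be taken in $\F_0\cap\OO_\rho$.
\end{lemma}

\begin{proof}
We use downward induction on $|G|$, and may assume that $G\in\Gamma$ and $|G|<d$. Write $\mu=x_v\mu'$ with $\supp\mu'=G$. Choose a real linear form $f$ that equals $1$ at $\hp(v)$ and vanishes on $\hp(G\setminus v)$. Choose a nonzero real linear form $f'$ that vanishes on $\hp(G)$. By \eqref{eq:theta},
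\[
\Big(\theta_f-\frac{f(t)}{f'(t)}\,\theta_{f'}\Big)\mu'=0.
\]
This expresses $\mu$ as an $\F_0$-linear combination of the monomials $x_u\mu'$ with $u\notin G$. If $G\not\subseteq Z_\rho$, then $\rho$ does not divide $f'(t)$, so the coefficients lie in $\OO_\rho$.
\end{proof}

For a linear functional $\phi$ on $\F[x_1,\dots,x_n]_d$, consider the $(d-1)$-chain
\[
c(\phi)=\sum_{|F|=d}[F]\,\phi(x_F)\,F.
\]
The summands do not depend on how the sets $F$ are ordered. The following correspondence is well known (compare \cite{Lee,KX}).

\begin{lemma}\label{lem:cycles}
If $\phi$ vanishes on $(\Theta_t)_d$, then $c(\phi)$ is a cycle. The map $\phi\mapsto c(\phi)$ is a bijection from the dual space of $A(\Sigma)_d$ onto the space of $(d-1)$-cycles of $\Sigma$ over $\F$. A functional $\phi$ on $A(\Sigma)_d$ vanishes on every monomial whose support is contained in no face occurring in $c(\phi)$.
\end{lemma}

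\begin{proof}
For an ordered $(d-1)$-set $G$, let $f=\det(t,\hp(G),\,\cdot\,)$. Then $f(t)=0$, and the coefficient of $G$ in the boundary of $c(\phi)$ is $\pm\phi(x_G\theta_f)=0$. Injectivity and the last statement follow from Lemma \ref{lem:straight}. Finally, $\Sigma$ is a matroid complex and hence Cohen--Macaulay. Therefore $\dim A(\Sigma)_d=h_d(\Sigma)=\dim\tilde H_{d-1}(\Sigma;\F)$, which gives surjectivity.
\end{proof}

Since $\F[\Delta]$ is Gorenstein, $A_d$ is one-dimensional and multiplication $A_j\times A_{d-j}\to A_d$ is a perfect pairing. Let $\vol:A_d\to\F$ be the isomorphism with $c(\vol)=[\Delta]$. Thus $\vol(x_F)=\pm1/[F]$ for each facet $F$. Lemma \ref{lem:straight} now shows that for each monomial $\mu$ of degree $d$,
\begin{equation}\label{eq:vol}
\vol(\mu)\in t_0^{-1}\F_0,\qquad\text{and}\qquad\vol(\mu)\in\OO_\rho\ \text{ whenever }\supp\mu\not\subseteq Z_\rho .
\end{equation}

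\section{Linear forms that annihilate all stresses}

In this section we prove the following description of $\K_i$, from which all the theorems in the introduction follow.

\begin{theorem}\label{thm:main}
Let $(\Delta,p)$ be admissible, let $2\le i\le d/2$, and let $a\in R_1$. Then $a\in\K_i$ if and only if
\[
[\Delta]=c_1+\dots+c_m
\]
for some real $(d-1)$-cycles $c_1,\dots,c_m$ of $\Delta(d-i)$ such that $a$ is affine on each $V(c_s)$.
\end{theorem}

Fix $a=\sum a_vx_v\in\K_i$. Since $a\bar A_{i-1}=0$, we have $aA_{i-1}\subseteq zA_{i-1}$. By Lemma \ref{lem:inj}, there is a unique $\F$-linear map $T:A_{i-1}\to A_{i-1}$ with
\[
ab=z\,T(b)\qquad\text{for all }b\in A_{i-1}.
\]
Explicitly, for a monomial $\mu$ of degree $i-1$ we can write $a\mu=\sum_j\theta_jb_j$ in $\R[\Delta]$, with $b_j\in R_{i-1}$. Then
\begin{equation}\label{eq:T}
T(\mu)=t_0b_0+\dots+t_db_d.
\end{equation}
We begin by finding the eigenvalues of $T$.

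\begin{proposition}\label{prop:eigen}
The map $T$ is diagonalizable, and its distinct eigenvalues are $f_1(t),\dots,f_m(t)$ for some real linear forms $f_1,\dots,f_m$. Let $E_s$ be the eigenspace of $f_s(t)$, and let
\[
W_s=\{v:a_v=f_s(\hp(v))\}.
\]
Then $x_vE_s=0$ for all $v\notin W_s$.
\end{proposition}

\begin{proof}
Let $\overline\F$ be an algebraic closure of $\F$. The derivations $\partial/\partial t_j$ extend uniquely to $\overline\F$.

Fix a vertex $v$, and let $r_v:A\to A^v$ be the natural surjection. Its kernel is generated by the non-faces of $\st(v)$, so it is annihilated by $x_v$. By Lemma \ref{lem:inj}, the equation $ab=zT_v(b)$ defines an endomorphism $T_v$ of $A^v_{i-1}$, and $r_vT=T_vr_v$. We claim that every eigenvalue $\xi\in\overline\F$ of $T_v$ satisfies
\begin{equation}\label{eq:pde}
\sum_{j=0}^d\hp(v)_j\,\frac{\partial\xi}{\partial t_j}=a_v .
\end{equation}

Let $D=\sum_j\hp(v)_j\,\partial/\partial t_j$, and consider the derivation
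\[
\delta=D+z\,\frac{\partial}{\partial x_v}
\]
of $\F[x_1,\dots,x_n,z]$. It annihilates each $\theta_j-t_jz$. It also annihilates the minimal generators of $I_{\st(v)}$, because none of them involves $x_v$. Hence $\delta$ induces a degree-preserving derivation of $A^v$, with $\delta(z)=0$ and $\delta(a)=a_vz$. Apply $\delta$ to $ab=zT_v(b)$ and cancel $z$. This gives
\[
\delta T_v-T_v\delta=a_v\cdot\mathrm{id}\qquad\text{on }A^v_{i-1}.
\]
Choose a basis of $A^v_{i-1}$, and let $M$ be the matrix of $T_v$. On coordinate vectors, $\delta$ acts as $D+B$ for some matrix $B$. Thus $D(M)+BM-MB=a_vI$. Multiplying by $M^{k-1}$ and taking traces, we obtain $D(\tr M^k)=ka_v\tr M^{k-1}$ for all $k\ge1$. If $n_\xi$ denotes the multiplicity of the eigenvalue $\xi$, this says that
\[
\sum_\xi n_\xi\,\xi^{k-1}(D\xi-a_v)=0\qquad\text{for all }k\ge1.
\]
The Vandermonde matrix of the distinct eigenvalues is invertible, so \eqref{eq:pde} follows.

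Now let $\xi$ be an eigenvalue of $T$, let $E\subseteq\overline\F\otimes_\F A_{i-1}$ be its generalized eigenspace, and let $W=\{v:x_vE\ne0\}$. If $v\in W$, then $r_v(E)\ne0$, so $\xi$ is an eigenvalue of $T_v$. By \eqref{eq:pde}, the real linear system
\[
\sum_j\hp(v)_j\,y_j=a_v\qquad(v\in W)
\]
has the solution $y_j=\partial\xi/\partial t_j$ over $\overline\F$. It therefore has a real solution. That is, some real linear form $f$ satisfies $f(\hp(v))=a_v$ for all $v\in W$. The form $a-\theta_f$ involves only variables that annihilate $E$, so by \eqref{eq:theta},
\[
z\,(T-f(t))E=(a-\theta_f)E=0.
\]
Hence $T$ acts on $E$ as the scalar $f(t)$, and $\xi=f(t)$. All the assertions follow.
\end{proof}

Let
\begin{equation}\label{eq:proj}
\pi_s=\prod_{r\ne s}\frac{T-f_r(t)}{f_s(t)-f_r(t)}
\end{equation}
be the projection of $A_{i-1}$ onto $E_s$. We next show that these projections are compatible with multiplication. This is the only step in which the case $d=2i$ needs a separate argument.

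\begin{proposition}\label{prop:exchange}
For all $s$, all $x,y\in A_1$, and all $b\in A_{i-2}$, we have $x\,\pi_s(yb)=y\,\pi_s(xb)$.
\end{proposition}

\begin{proof}
By linearity, we may assume that $x$ and $y$ are variables and that $b$ is a monomial. Put
\[
\omega_s=x\,\pi_s(yb)-y\,\pi_s(xb)\in A_i.
\]
Then $\sum_s\omega_s=0$. Moreover, by Proposition \ref{prop:eigen},
\begin{equation}\label{eq:omega}
a\omega_s=f_s(t)\,z\omega_s,\qquad\text{and}\qquad x_v\omega_s=0\ \text{ for }v\notin W_s.
\end{equation}

\emph{Step 1: $z\omega_s=0$.} Let $N$ be the kernel of $z:A_i\to A_{i+1}$. We first check that $aN=0$. If $d>2i$, then $N=0$ by Lemma \ref{lem:inj}. If $d=2i$ and $w\in N$, then $awb'=wzT(b')=0$ for all $b'\in A_{i-1}$, so $aw=0$ by Poincar\'e duality.

Let $\Omega_k=\sum_sf_s(t)^k\omega_s$. Then $\Omega_0=0$ and $z\Omega_{k+1}=a\Omega_k$. By induction, $\Omega_k\in N$ for all $k\ge0$. Inverting a Vandermonde matrix shows that $\omega_s\in N$ for every $s$.

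This proves the proposition for $d>2i$, so assume from now on that $d=2i$. Fix $s$, and define an $\R$-linear map $\sigma:R_i\to\F$ by $\sigma(q)=\vol(q\,\omega_s)$. By Step 1 and \eqref{eq:theta}, $\sigma$ factors through $\bar A_i$. By Poincar\'e duality, it suffices to show that $\sigma=0$. For a subring $\OO$ of $\F$ containing $\R$, let $L_j(\OO)\subseteq A_j$ be the $\OO$-span of the monomials of degree $j$ in $x_1,\dots,x_n$.

\emph{Step 2: the values of $\sigma$ are homogeneous of degree $-1$.} By \eqref{eq:T}, each factor in \eqref{eq:proj} preserves $L_{i-1}(\F_0)$. Hence $\omega_s\in L_i(\F_0)$, and \eqref{eq:vol} gives $\sigma(R_i)\subseteq t_0^{-1}\F_0$.

\emph{Step 3: the values of $\sigma$ have no poles.} Fix an irreducible polynomial $\rho\in\R[t]$. We claim that $\sigma(R_i)\subseteq\OO_\rho$. By Lemma \ref{lem:hyperplane}, applied to $Z_\rho$, it is enough to show that $\sigma(\mu)\in\OO_\rho$ for each monomial $\mu\in R_i$ that is divisible by some $x_v$ with $v\notin Z_\rho$. If $v\notin W_s$, then $\sigma(\mu)=0$ by \eqref{eq:omega}. So let $v\in W_s$, and put
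\[
J=\{r:\rho\text{ divides }f_r(t)-f_s(t)\}.
\]
Suppose that $r\in J\setminus\{s\}$. Then $\rho$ is a scalar multiple of the linear form $f_r-f_s$. Since $v\notin Z_\rho$, we get $f_r(\hp(v))\ne f_s(\hp(v))=a_v$. Thus $v\notin W_r$, and so $\mu\omega_r=0$. Consequently,
\begin{equation}\label{eq:cluster}
\sigma(\mu)=\vol\Big(\mu\sum_{r\in J}\omega_r\Big).
\end{equation}

For $r\in J$ and $r'\notin J$, the difference $f_r(t)-f_{r'}(t)$ is a unit of $\OO_\rho$. Hence the polynomials
\[
\Phi=\prod_{r\in J}(Y-f_r(t))\qquad\text{and}\qquad\Psi=\prod_{r\notin J}(Y-f_r(t))
\]
satisfy $\alpha\Phi+\beta\Psi=1$ for some $\alpha,\beta\in\OO_\rho[Y]$. It follows that $\sum_{r\in J}\pi_r=\beta(T)\Psi(T)$. By \eqref{eq:T}, this map preserves $L_{i-1}(\OO_\rho)$, so $\sum_{r\in J}\omega_r\in L_i(\OO_\rho)$. The right-hand side of \eqref{eq:cluster} is therefore an $\OO_\rho$-linear combination of values of $\vol$ on monomials divisible by $x_v$. These values lie in $\OO_\rho$ by \eqref{eq:vol}, which proves the claim.

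By Step 3, the values of $\sigma$ are polynomials. By Step 2, they are zero.
\end{proof}

We can now split the fundamental cycle.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $a\in\K_i$, and keep the notation above. For linear forms $u_1,\dots,u_d$ in $\F[x_1,\dots,x_n]$, consider the expression
\[
\vol\big(\pi_s(u_1\cdots u_{i-1})\,u_i\cdots u_d\big).
\]
It is symmetric in $u_1,\dots,u_{i-1}$ and in $u_i,\dots,u_d$. By Proposition \ref{prop:exchange}, it is also unchanged when $u_{i-1}$ and $u_i$ are swapped. Hence it is symmetric in all $d$ arguments, and it defines a linear functional $\phi_s$ on $\F[x_1,\dots,x_n]_d$. We have $\sum_s\phi_s=\vol$.

Any $d-i+1$ factors of a product can be placed in the positions $i,\dots,d$. Therefore $\phi_s$ vanishes on the multiples of each of the following:
\begin{itemize}
\item the elements of $\Theta_t$;
\item the variables $x_v$ with $v\notin W_s$;
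\item the monomials $x_G$ with $G\notin\Delta$ and $|G|\le d-i+1$.
\end{itemize}
By Lemma \ref{lem:cycles}, $c(\phi_s)$ is a cycle of $\Delta(d-i)$ over $\F$ with vertices in $W_s$. These cycles sum to $c(\vol)=[\Delta]$. To obtain real cycles with the same properties, apply to all coefficients an $\R$-linear map $\F\to\R$ that sends $1$ to $1$.

Conversely, let $[\Delta]=\sum_sc_s$ as in the statement, with $a_v=f_s(\hp(v))$ for $v\in V(c_s)$. The $c_s$ are cycles of $\Sigma$, by genericity or by Lemma \ref{lem:radon}. By Lemma \ref{lem:cycles}, $c_s=c(\phi_s)$ for functionals $\phi_s$ on $A(\Sigma)_d$ with $\sum_s\phi_s=\vol$. The same lemma shows that $\phi_s$ vanishes on the multiples of $x_v$ for $v\notin V(c_s)$, and on the multiples of $(I_\Delta)_{d-i+1}$. In particular, for every $q$ of degree $d-1$,
\[
\phi_s(aq)=\phi_s(\theta_{f_s}q)=f_s(t)\,\phi_s(zq).
\]
Fix $b\in R_{i-1}$. The map $q\mapsto\sum_sf_s(t)\phi_s(bq)$ is a well-defined functional on $A_{d-i+1}$. By Poincar\'e duality, it equals $q\mapsto\vol(b'q)$ for some $b'\in A_{i-1}$. For every $q$ of degree $d-i$, we then have
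\[
\vol(abq)=\sum_sf_s(t)\,\phi_s(bzq)=\vol(zb'q).
\]
Hence $ab=zb'$ in $A$, and so $ab=0$ in $\bar A$. Thus $a\in\K_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:aff}]
Under the hypothesis, $\Delta(d-i)=\Delta$. Every nonzero $(d-1)$-cycle of $\Delta$ is a multiple of $[\Delta]$, so it involves all the vertices. By Theorem \ref{thm:main}, each $a\in\K_i$ is affine on $[n]$. Hence $\K_i$ is the span of $\theta_0,\dots,\theta_d$. Taking annihilators gives $R_{i-1}\circ\Stress_i=\Stress_1$. Thus $\Stress_i$ determines the affine dependencies of the points $p(v)$, and with them the map $p$ up to an invertible affine transformation.
\end{proof}

For a polytope satisfying the hypothesis of Theorem \ref{thm:aff}, the space $\Stress_i$ determines the polytope, and so it determines $\Stress_k$ for every $k$. This confirms \cite[Conjecture 1.3]{NZ2} as well.

\section{Chambers and the combinatorial type}

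In this section $P$ is a simplicial $d$-polytope, $\Delta=\partial P$, and $2\le i\le d/2$. The word chamber means $i$-chamber. By Lemma \ref{lem:radon}, the set $X$ from the introduction is a geometric realization of the $(d-1)$-skeleton of $\Delta(d-i)$. Since $X$ lies in $P$ and contains the boundary of $P$, the chambers are the bounded components of $\R^d\setminus X$.

We recall the basic properties of winding numbers. A real $(d-1)$-cycle $c$ of $\Delta(d-i)$ has a winding number that is constant on each component of $\R^d\setminus X$ and vanishes outside $\conv p(V(c))$. The coefficient of a simplex in $c$ is, up to sign, the jump of the winding number across that simplex. By Alexander duality, winding numbers give an isomorphism from the space of these cycles to the space of real functions on the set of chambers.

Orient $\Delta$ so that $[\Delta]$ has winding number $1$ on every chamber. For a chamber $C$, let $c_C$ be the cycle with winding number $1$ on $C$ and $0$ on the other chambers. Every simplex that occurs in $c_C$ lies in the closure of $C$. Therefore
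\begin{equation}\label{eq:chambers}
[\Delta]=\sum_Cc_C,\qquad V(c_C)\subseteq V(C),\qquad C\subseteq\conv p(V(C)).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:chambers}]
By taking annihilators, it suffices to prove that
\begin{equation}\label{eq:K}
\K_i=\{a\in R_1: a\text{ is affine on }V(C)\text{ for every chamber }C\}.
\end{equation}
The inclusion $\supseteq$ follows from \eqref{eq:chambers} and Theorem \ref{thm:main}.

For the other inclusion, let $a\in\K_i$, and write $[\Delta]=\sum_sc_s$ as in Theorem \ref{thm:main}. Given a chamber $C$, some $c_s$ has nonzero winding number on $C$. Then the closure of $C$ lies in $\conv p(V(c_s))$. A vertex of $P$ is not a convex combination of other vertices, so $V(C)\subseteq V(c_s)$. Hence $a$ is affine on $V(C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comb}]
Let $\Delta'=\partial P'$. Assume (2). By \eqref{eq:K}, the linear forms given by the coordinates of $p'$ lie in $\K_i(P)$. Since $\Delta=\Delta'$, it follows that $\Stress_i(P)\subseteq\Stress_i(P')$. Both spaces have dimension $g_i(\Delta)$, so (1) holds.

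Now assume (1). Then $\K_i(P)=\K_i(P')$, and this space contains the linear forms given by the coordinates of $p'$. By \eqref{eq:K}, it only remains to show that $\Delta=\Delta'$. Suppose not, and let $F$ be a set of minimum size that is a face of exactly one of the two complexes. Condition (1) is symmetric, so we may assume that $F\in\Delta'$. Then $F$ is a missing face of $\Delta$, and $i+1\le|F|\le d$.

\emph{Case 1: $|F|\le d-i+1$.} Then $F$ is contained in no face $G$ of $\Delta(d-i)$. If a point in the relative interior of $\conv p(F)$ were to lie in $\conv p(G)$, the difference of the two convex combinations would be a nonzero affine dependence of the kind excluded by Lemma \ref{lem:radon}. So this relative interior misses $X$, and therefore lies in a single chamber $C$ of $P$. In particular, $F\subseteq V(C)$. By \eqref{eq:chambers}, the barycenter $y$ of $p(F)$ is an interior point of $Q=\conv p(V(C))$.

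Since $F$ is a face of $P'$, a supporting hyperplane of $P'$ gives a form $a\in\K_i(P')$ with $a_v=0$ for $v\in F$ and $a_v>0$ for $v\notin F$. As $a\in\K_i(P)$, there is an affine function $f$ on $\R^d$ with $f(p(v))=a_v$ for all $v\in V(C)$. This function is nonnegative on $Q$ and vanishes at the interior point $y$, so it is identically zero. Hence $V(C)\subseteq F$. This is impossible, because $|V(C)|\ge d+1$.

\emph{Case 2: $|F|\ge d-i+2$.} Here we use the argument by which Perles and Dancis recover a sphere from its middle skeleton; see \cite{Kalai,Dancis}. Let $j=d-|F|$, so that $0\le j\le i-2$, and let $W=[n]\setminus F$. The complex $\Delta_F$ is a sphere of dimension $|F|-2$, while $\Delta'_F$ is a simplex. By Alexander duality, $\tilde H_j(\Delta_W;\R)\ne0$ and $\tilde H_j(\Delta'_W;\R)=0$. But these groups depend only on the $(j+1)$-skeleta, which coincide because $j+1\le i-1$. This contradiction completes the proof.
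\end{proof}

We now illustrate Theorem \ref{thm:chambers} in three situations. For $d\ge5$, the following corollary is contained in \cite[Proposition 3.2]{MNZ}. For $d=4$, that proposition gives only an inequality.

\begin{corollary}
For every simplicial $d$-polytope with $d\ge4$, the dimension of the degree one part of the socle of $\bar A$ equals the number of missing $(d-1)$-faces.
\end{corollary}

\begin{proof}
The space in question is $\K_2/\langle\theta_0,\dots,\theta_d\rangle$. If there are $m$ missing $(d-1)$-faces, they cut $P$ into $m+1$ prime polytopes whose interiors are the $2$-chambers. These polytopes can be ordered so that each one after the first shares exactly $d$ affinely independent vertices with the union of the earlier ones. By \eqref{eq:K}, $\dim\K_2=d+1+m$.
\end{proof}

\begin{example}
Theorem \ref{thm:chambers} gives affine reconstruction for some polytopes that violate the hypothesis of Conjecture \ref{conj:aff}. Let $3\le i\le d/2$, and let $b$ be the barycenter of $G=\{e_2,\dots,e_d\}$, where $e_1,\dots,e_d$ is the standard basis. For small $\varepsilon>0$, let $P$ have the vertices $\pm e_2,\dots,\pm e_d$ and $u_\pm=\pm e_1+(1+\varepsilon)b$. Then $\Delta$ is obtained from the boundary of the cross-polytope by the bistellar flip that removes $G$ and inserts the edge $u_+u_-$. The missing faces are the sets $\{e_j,-e_j\}$ and $\{u_+,u_-,-e_j\}$ for $j\ge2$, together with $G$, which has dimension $d-2\ge d-i+1$.

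Thus $\Delta(d-i)$ is the union of $\Delta$ and the simplex on $G\cup\{u_+,u_-\}$. There are two chambers. One is the interior of this simplex, and the closure of the other contains every vertex. Hence $R_{i-1}\circ\Stress_i=\Stress_1$.
\end{example}

\begin{remark}
If $g_i(\Delta)=0$, then $\K_i=R_1$, so by \eqref{eq:K} every $V(C)$ is affinely independent. Each $c_C$ is then the boundary of a $d$-simplex of $\Delta(d-i)$, and these simplices triangulate $P$ with no interior faces of dimension $\le d-i$. So Theorem \ref{thm:chambers} contains the theorem of Murai and Nevo \cite{MN} that simplicial polytopes with $g_i=0$ are $(i-1)$-stacked.
\end{remark}

\section{Stresses of intermediate degree}

Suppose that $\Delta$ has no missing faces of dimension $\ge d-i+1$, and let $1\le k<i$. The equality
\begin{equation}\label{eq:inter}
R_{i-k}\circ\Stress_i=\Stress_k
\end{equation}
holds for all such $k$ when $d>2i$, by \cite[Theorem 3.1]{MNZ}. When $d=2i$, it holds for $k=1$ by Theorem \ref{thm:aff}. In the latter case it can fail for every $k>i/2$, as the following example shows (see also \cite[Section 6]{NZ3}).

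\begin{example}\label{ex:join}
Let $\Delta$ be the join of three copies of the boundary of a $2m$-simplex, with any admissible embedding. Let $d=6m$ and $i=3m$. All missing faces have dimension $2m<d-i+1$. The $h$-polynomial is $(1+y+\dots+y^{2m})^3$, which gives
\[
g_k=\min\{k+1,\ 2(i-k)+1\}\qquad\text{for }0\le k\le i.
\]
In particular, $\Stress_i$ is one-dimensional. Hence $\dim(R_{i-k}\circ\Stress_i)\le g_{i-k}\le i-k+1$. This is smaller than $g_k$ whenever $i/2<k<i$.
\end{example}

For $d=4$ and $d=6$, Theorem \ref{thm:aff} and Example \ref{ex:join} together determine exactly the values of $k$ for which \eqref{eq:inter} always holds. For larger $d$, the range $2\le k\le i/2$ is not needed for either reconstruction conjecture, and we have not settled it. A form of degree $k\ge2$ that annihilates $\Stress_i$ yields a map $A_{i-k}\to A_{i-1}$ rather than an endomorphism, so the eigenvalue argument of Section 3 does not apply.

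\begin{question}
Let $(\Delta,p)$ be admissible with $d=2i$, and suppose that $\Delta$ has no missing faces of dimension $\ge i+1$. Does \eqref{eq:inter} hold for all $2\le k\le i/2$?
\end{question}

\end{document}
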